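# Invariant tori of finite and infinite dimension for fully nonlinear autonomous NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reversible, fully nonlinear Schrödinger equations on the circle for which Feola and Procesi constructed analytic quasi-periodic solutions. For an open and dense class of these equations we construct infinite-dimensional invariant tori, without forcing or external parameters. They carry spatially analytic almost periodic solutions and accumulate on the finite-dimensional tori. We also extend the finite-dimensional theorem to any number of frequencies, to all sites except at most three integers, and to amplitude sets of asymptotically full measure.

## 1. Introduction

We consider small odd solutions of
$$u_t=-iF(u,u_x,u_{xx}),\qquad F(\eta)=\eta_2+f(\eta_0,\eta_1,\eta_2),\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1}$$
As in [FP], $f$ is real analytic near $0\in\mathbb C^3$, $f=f_3+O(|\eta|^5)$ with $f_3$ cubic, and
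$$f(-\eta_0,\eta_1,-\eta_2)=-f(\eta),\quad f(\bar\eta)=\overline{f(\eta)},\quad f(e^{i\alpha}\eta)=e^{i\alpha}f(\eta),\quad \partial_{\eta_2}f\in\mathbb R. \tag{H}$$
Set
$$\mathfrak p(k)=f_3(1,ik,-k^2).$$
This is an even real polynomial of degree at most six. Its $k^6$ coefficient is $-a_5$, where $a_5$ is the coefficient of $|u_{xx}|^2u_{xx}$ in $f$. Unless $\mathfrak p\equiv0$, it has at most three positive zeros.

### Previous results

Building on [BBM], Feola and Procesi [FP] constructed analytic, linearly stable quasi-periodic solutions of (1) for a set of amplitudes of positive measure. They require $d>2$ frequencies and generic sites. They also exclude three families of cubic terms, one of which is $\mathfrak p\equiv0$. In higher dimension, You and Yuan [YY] treat quasi-linear equations when the number of frequencies does not exceed the space dimension.

Infinite-dimensional KAM tori without external parameters were first constructed by Bernier, Grébert and Robert [BGR], for semilinear NLS. Bernier and Procesi [BP] obtained full-dimensional tori for that equation. Wu and Yuan [WY] treat a perturbed mKdV equation, and Huang [H] treats generalized Benjamin–Ono equations. In these four works the nonlinearity has lower order than the linear part. For a quasi-linear Airy equation, almost periodic solutions are known under external forcing [CMP].

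### Results

Fix $s\ge6$ and $\sigma>0$. Let $H^{s,\sigma}$ have squared norm $\sum(1+|n|)^{2s}e^{2\sigma|n|}|\hat g_n|^2$, and put $H^s=H^{s,0}$. We write $\langle\cdot\rangle$ for the spatial mean.

**Theorem A.** Let $S\subset\{1,2,\dots\}$ be finite and nonempty, with $\mathfrak p(v)\ne0$ for $v\in S$. For small $\varepsilon>0$ there are compact sets $\mathcal C_\varepsilon\subset[\frac12,\frac32]^S$, whose measure tends to $1$ as $\varepsilon\to0$, with the following property.

For $\zeta\in\mathcal C_\varepsilon$, equation (1) has solutions $U(\theta+\nu t,x)$, $\theta\in\mathbb T^S$. The function $U$ is analytic, odd in $x$, and satisfies $U(-\theta,x)=\overline{U(\theta,x)}$. Uniformly in $\zeta$, and on a fixed complex strip,
$$U=\varepsilon\sum_{v\in S}\sqrt{\zeta_v}\,e^{i\theta_v}\sin vx+o(\varepsilon),\qquad \nu=(v^2)_{v\in S}+\varepsilon^2M\zeta+o(\varepsilon^2),$$
where
$$M_{vh}=\tfrac14\mathfrak p(v)\delta_{vh}+\big\langle v^2\partial_{\eta_2}f_3-\partial_{\eta_0}f_3\big\rangle\big|_{u=\sin hx}.$$
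We have $\nu\cdot\ell\neq0$ for all nonzero integer vectors with $\sum\ell_v=0$, and for all nonzero integer vectors if $M$ is invertible. The torus is linearly stable: every odd $H^{s+2}$ solution of the linearized equation is bounded up to a tangential drift $t\,c\cdot\partial_\theta U$.

**Theorem B.** Assume in addition that $a_5\ne0$, and let $\varepsilon$ be small. For every $\zeta\in\mathcal C_\varepsilon$ and every $\varrho>0$ there are an infinite set $S_\infty\supset S$, a vector $\nu^\infty\in\mathbb R^{S_\infty}$ and a continuous injection $U_\infty:\mathbb T^{S_\infty}\to H^{s,\sigma/2}_{\rm odd}$ such that:

1. $U_\infty(\theta+\nu^\infty t)$ solves (1) for every $\theta$.
2. $\sup_\theta\|U_\infty(\theta)-U(\theta|_S)\|_{H^{s,\sigma/2}}<\varrho$.
3. $\nu^\infty\cdot\ell\ne0$ for every nonzero finitely supported integer vector with $\sum\ell_v=0$.

These solutions are almost periodic and not quasi-periodic.

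For example, Theorem B applies to $f=|u|^2u+c|u_{xx}|^2u_{xx}$ with any real $c\neq0$. To our knowledge, it is the first KAM construction of infinite-dimensional tori for an autonomous dispersive equation whose nonlinearity has the same order as its linear part. The set $S_\infty$ is sparse and is chosen in the proof.

Theorem A removes from [FP] the restriction $d>2$ and two of the three excluded families. It replaces genericity of the sites by an explicit condition, and it gives asymptotically full measure. The family $\mathfrak p\equiv0$ cannot be included in general. It contains the example of [FP] in which $u+|u|^2u$ solves the linear equation, so that all small solutions are periodic.

### Method and conventions

We first transform (1) exactly into a semilinear equation. The transformation combines nonlinear versions of the changes of space and time in [BBM, FP] with a gauge transformation as in [HO]. Theorem A then follows from a bounded KAM scheme in the style of [KP, P1].

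For Theorem B we open one mode at a time, following [P2, BGR]. As in [H], the twist of a sufficiently high mode is computed as an average over the preceding torus. We do this computation in the original space variable (Section 6).

Function spaces are regarded as real. "Holomorphic" refers to their complexifications, in which $g$ and $\bar g$ are independent. For odd $g$ write $g=\sum g_k\sin kx$, and let $e_k$ be the complexified vector $(g,\bar g)=(\sin kx,0)$. The operator $\partial^{-1}$ gives the zero-mean primitive of $g-\langle g\rangle$, and $\mathbb E$ averages over all angles.

All changes of variables below commute with the gauge action $u\mapsto e^{i\alpha}u$ and with conjugation. All evolution equations are gauge equivariant and are reversed by conjugation.

## 2. Reduction to a semilinear equation

### Space and time

Put $a=\partial_{\eta_2}f$, $b=\partial_{\bar\eta_2}f$ and $Ah=-i((1+a)h+b\bar h)$. Since $a$ is real, $A^2=-\lambda^2$, where $\lambda=((1+a)^2-|b|^2)^{1/2}$. Thus $J=A/\lambda$ satisfies $J^2=-1$.

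For small odd $u$, let $p=u_{xx}$. Define a number $\mu(p)$ and an odd diffeomorphism $Y$ of $\mathbb T$ by
$$\mu=\langle\lambda^{-1/2}\rangle^2,\qquad Y_x=(\mu\lambda)^{-1/2}.$$
Then $\mu AY_x^2=J$. In the time $\tau$ defined by $dt=\mu\,d\tau$, equation (1) becomes
$$p_\tau=X^0(p):=-i\mu(p)\,\partial_x^2F(\partial^{-2}p,\partial^{-1}p,p). \tag{2}$$

Let $\chi=Y^{-1}$, $\rho=\chi_y$ and $Z=(Z_0,Z_1,P)=(u,u_x,u_{xx})\circ\chi$. Then
$$\mu=\langle\lambda(Z)^{1/2}\rangle^{-2},\quad \rho=(\mu\lambda(Z))^{1/2},\quad Z_1=\partial^{-1}(\rho P)-\langle\rho\,\partial^{-1}(\rho P)\rangle,\quad Z_0=\partial^{-1}(\rho Z_1).$$
By the implicit function theorem, these equations determine $Z,\mu,\rho$ as holomorphic functions of small $P$. This holds in $C^1$, $H^r$ and $H^{r,\sigma}$ for $r\ge1$, whether or not $P$ is odd. For odd $P$ we recover $\chi=y+\partial^{-1}\rho$ and $u=Z_0\circ\chi^{-1}$. In particular, $u$ and $p$ are holomorphic in $P\in H^{s,\sigma}_{\rm odd}$, with values in $H^{s,\sigma/2}$.

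Put $D=\rho^{-1}\partial_y$ and $V=\chi_\tau/\rho$. The chain rule and $\rho_\tau=(\rho V)_y$ give
$$Z_\tau=-i\mu(F,DF,D^2F)+VZ_y,\qquad V=\partial^{-1}E,\qquad \mu_\tau=-2\mu\langle E\rangle, \tag{3}$$
where $E=\frac12\,d\log\lambda(Z)[-i\mu(F,DF,D^2F)]$. Hence
$$P_\tau=X^1(P):=J(Z)P_{yy}+B+VP_y, \tag{4}$$
where $B$ is a polynomial of degree at most two in $P_y,\bar P_y$, with coefficients analytic in $(Z,\mu)$.

**Proposition 1.** There are maps $\Psi=\mathrm{id}+O(3)$ and $N=O(3)$, holomorphic from a ball of $H^s$ to $H^s$ and likewise for $H^{s,\sigma}$, that commute with translations and preserve oddness. On odd functions, $w=\Psi(P)$ transforms (4) into
$$w_\tau=X(w):=-iw_{yy}+N(w). \tag{5}$$
There is also a holomorphic functional $\kappa$ on a ball of $C^1$ such that, uniformly on a complex ball of $H^s_{\rm odd}$,
$$(dN(w)e_k)_k=\kappa(P)+O(1/k). \tag{6}$$

*Proof.* Give $\partial_y^rP$ weight $r$ for $r\geq1$, give $V$ weight $1$, and give $\langle E\rangle$ weight $2$. Let $\mathcal P_n$ denote the polynomials of weight at most $n$ in these quantities and their conjugates, with coefficients analytic in $(Z,\mu)$. Matrix coefficients are allowed. By (3), $\partial_y\mathcal P_n\subset\mathcal P_{n+1}$ and $Z_\tau,\mu_\tau\in\mathcal P_2$.

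Write $\equiv$ for equality modulo elements of $\mathcal P_5$ containing no derivative of order above three. Differentiating (4) gives
$$\partial_\tau P_{yyy}\equiv J\partial_y^5P+(V+G)\partial_y^4P,$$
where $G\in\mathcal P_1$ does not contain $V$.

The matrix $\Lambda=(1+iJ)/2$ is close to the identity and satisfies $\Lambda J=-i\Lambda$. So $W_0=\Lambda P_{yyy}$ satisfies
$$(\partial_\tau+i\partial_y^2)W_0\equiv(V+g_1)\partial_yW_0+g_2\partial_y\overline{W_0}.$$
The complex scalars $g_1,g_2\in\mathcal P_1$ do not contain $V$. They vanish to second order at $P=0$, and by (H) they are odd in $y$.

Set $W_1=W_0+\frac i2g_2\overline{\Lambda P_{yy}}$. The fourth-order part of $(\partial_\tau+i\partial_y^2)\overline{\Lambda P_{yy}}$ is that of $2i\partial_y\overline{W_0}$. Moreover $\partial_\tau g_2\in\mathcal P_3$, because $g_2$ does not contain $V$. Therefore
$$(\partial_\tau+i\partial_y^2)W_1=(V+g_1)\partial_yW_1+R,\qquad R\equiv0.$$
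The odd function $V+g_1$ has zero mean. With $\alpha=\frac i2\partial^{-1}(V+g_1)$ and $W=e^\alpha W_1$, we obtain
$$(\partial_\tau+i\partial_y^2)W=e^\alpha R+(\alpha_\tau+i\alpha_{yy}+i\alpha_y^2)W. \tag{7}$$
The map $\alpha$ is holomorphic $H^r\to H^r$ for $r\ge3$. Hence $\alpha_\tau=d\alpha(P)X^1(P)$ is holomorphic $H^{s-1}\to H^{s-3}$.

Define $\Psi(P)=\langle P\rangle+\partial^{-3}W$. Define $N\circ\Psi$ by applying $\partial^{-3}$ to the right side of (7). These formulas make sense for all small $P$ and respect translations and the symmetries. The map $\Psi$ is locally biholomorphic in $H^{s-1}$, $H^s$ and $H^{s,\sigma}$. This proves (5).

Counting weights shows that $R$ is affine in $P_{yyy}$, with coefficient in $\mathcal P_2$. Thus
$$N(w)=\partial^{-3}\big((b_1+\alpha_\tau)w_{yyy}+b_2\bar w_{yyy}\big)+N_1(w).$$
Here $b_1\in\mathcal P_2$, both $b_1,b_2$ are holomorphic $H^{s-1}\to H^{s-3}$, and $N_1$ is holomorphic $H^{s-1}\to H^s$. Since $\langle\alpha_\tau\rangle=0$, (6) holds with $\kappa=\langle b_1\rangle$. Integration by parts removes $P_{yy}$ from $V$, $\langle E\rangle$ and $\langle b_1\rangle$. So $\kappa$ is holomorphic on $C^1$. ∎

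Write $\Psi^0$ for the map $p\mapsto w$. At a small real analytic $p$, its differential is an isomorphism of $H^s_{\rm odd}$, because
$$\delta p=(\delta P-\rho^{-1}P_y\,\partial^{-1}\delta\rho)\circ Y. \tag{8}$$

**Lemma 2.** On odd functions, a change of variables $\mathrm{id}+O(3)$, holomorphic in both spaces, transforms (5) into
$$\dot w_k=i\Big(k^2+\frac{\mathfrak p(k)}{4k^4}|w_k|^2+c(w)\Big)w_k+O(5),\qquad c(w)=\sum_hc_h|w_h|^2. \tag{9}$$
Here $c(u_{xx})=-\langle\partial_{\eta_0}f_3\rangle$, so the $c_h$ are real and bounded. The quadratic part of $\kappa$ is $ic$.

*Proof.* The linear flow is isometric and $2\pi$-periodic. Integration along it therefore gives a bounded cubic generator that removes the nonresonant cubic terms. The resonant cubic terms of (5) and (2) agree, since $\Psi^0=\mathrm{id}+O(3)$.

In the exponential basis, the conditions $j_1-j_2+j_3=k$ and $j_1^2-j_2^2+j_3^2=k^2$ force $j_2\in\{j_1,j_3\}$. The resonant part of $f_3$ is therefore
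$$\Big(\sum_{r=0}^2(ik)^r\langle\partial_{\eta_r}f_3\rangle-\mathfrak p(k)|\hat u_k|^2\Big)\hat u_k.$$
The term $r=1$ vanishes by parity. The term $r=2$ is cancelled by $\mu=1-\langle\partial_{\eta_2}f_3\rangle+O(4)$. Since $|\hat u_k|=|u_k|/2$, we get (9).

By translation and gauge invariance, the quadratic part of $\kappa$ is diagonal. Letting $k\to\infty$ in (6) identifies its coefficients as $ic_h$. ∎

## 3. A bounded KAM theorem

Let $S$ be finite and $d=|S|$. We use variables $\theta\in\mathbb T^S$ and $z=(I,(z_k)_{k\notin S})$, where $I\in\mathbb R^S$. The gauge action is $(\theta+\alpha\mathbf 1,I,e^{i\alpha}z_k)$, and conjugation is $(-\theta,I,\bar z_k)$.

Everything depends on a parameter in a compact set $\Pi\subset\mathbb R^d$. Let $|\cdot|_L$ be the supremum plus the Lipschitz constant in this parameter. For frequency sequences we also take the supremum over indices. Let $\|R\|_a$ be the supremum of $|R|_L$ on $|\operatorname{Im}\theta|<a$, $\|z\|<1$. We compute it in both $H^s$ and $H^{s,\sigma}$ and take the larger value.

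For real $\Omega=(\Omega_k)_{k\ge1}$, put $\omega=\Omega|_S$ and define the field
$$\mathcal N_\Omega:\qquad \dot\theta=\omega,\quad \dot I=0,\quad \dot z_k=i\Omega_kz_k.$$
The *jet* of a field $R$ is $(R^\theta(\theta,0),\,R^z(\theta,0)+\partial_zR^z(\theta,0)z)$. A map is *affine* if it has the form $(\theta+g(\theta),\,z+h(\theta)+H(\theta)z)$.

A nonzero integer vector $(\ell,l)$, with $\ell$ indexed by $S$ and $l$ by its complement, is *admissible* if $|l|_1\le2$ and $\sum\ell_v+\sum l_k=0$. Put $[l]=1+|\sum l_kk^2|$. Condition $D(\gamma)$ is
$$|\omega\cdot\ell+\Omega\cdot l|\ge\gamma[l](1+|\ell|)^{-d-3}\qquad\text{for all admissible }(\ell,l).$$

Call $\Omega$ *robust*, with constants $C_0,\gamma_0$, if all $\Omega_k$ are $C_0$-Lipschitz and the following holds. Whenever $|\Omega'-\Omega|_L\le\gamma_0$ on a compact subset of $\Pi$, and $\gamma\le\gamma_0$, the set where $\Omega'$ violates $D(\gamma)$ has measure at most $C_0\gamma$.

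We check robustness with the following consequence of Fubini's theorem. On a bounded set,
$$\operatorname{meas}\{|c\cdot\xi+g(\xi)|<\beta\}\le C\beta/|c|\qquad\text{if }\operatorname{Lip}g\le|c|/2. \tag{10}$$
In our applications, $D(\gamma)$ can fail only for $[l]=O(1+|\ell|)$, and there are $O((1+|\ell|)^2)$ such $l$. The divisors to which (10) applies with $|c|\ge c_0|\ell|>0$ thus exclude total measure $O(\gamma)$.

**Proposition 3.** Let $\Omega$ be robust and $\gamma\le\gamma_0$. There are $e_*,C>0$, depending only on $d,a,C_0,\gamma_0,\gamma$, such that the following holds if $e=\|R\|_a\le e_*$.

On a compact set $\Pi_*$ with $\operatorname{meas}(\Pi\setminus\Pi_*)\le3C_0\gamma$, there are an affine map $\Gamma$ and frequencies $\Omega^*$ satisfying $D(\gamma)$, with
$$\|\Gamma-\mathrm{id}\|_{a/2}+|\Omega^*-\Omega|_L\le Ce,\qquad \Gamma^*(\mathcal N_\Omega+R)=\mathcal N_{\Omega^*}+Q,\qquad \operatorname{jet}Q=0.$$
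The field $Q$ is holomorphic and bounded in $|\cdot|_L$ on $|\operatorname{Im}\theta|<a/2$, $\|z\|<1/2$.

*Proof.* By gauge equivariance, the divisor of each Fourier–Taylor coefficient of $\operatorname{jet}R$ has an index that is admissible or zero. Reversibility makes the coefficients of the $\theta$-component real and the others imaginary. Since $\dot I$ is real, the zero-index part $[R]$ is a real frequency correction.

Under $D(\gamma)$, solve
$$[G,\mathcal N_\Omega]=[R]-\operatorname{jet}R \tag{11}$$
coefficientwise, setting the zero-index coefficients of $G$ to zero. If $(R_{kh})$ is bounded on a weighted $\ell^2$ space, so is $(|R_{kh}|/(1+|k-h|))$, by Cauchy–Schwarz in each row. For matrix entries we have $[l]\ge1+|k-h|$. Hence
$$\|G\|_{a-b}\le C\gamma^{-2}b^{-C}e.$$
The flow $\Phi^t$ of $G$ is affine, respects the symmetries, and satisfies
$$(\Phi^1)^*(\mathcal N_\Omega+R)=\mathcal N_\Omega+[R]+(R-\operatorname{jet}R)+\int_0^1(\Phi^t)^*\big[G,R+(1-t)[G,\mathcal N_\Omega]\big]\,dt.$$
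Identities involving $\mathcal N_\Omega$ are understood on its domain, which the flow preserves by (11).

Now replace $z$ by $e^{1/2}z$. The term $R-\operatorname{jet}R$ gains a factor $e^{1/2}$, while the integral loses at most $e^{-1/2}$. By Cauchy estimates, the new perturbation has norm at most $C\gamma^{-2}b^{-C}e^{3/2}$ on the strip $a-3b$.

Iterate with $b_n=2^{-n}a/24$, imposing $D(2^{-n}\gamma)$ on the current frequencies. Then $e_{n+1}\le C^{n+1}e_n^{3/2}$. In the original scale, the corrections to the maps and frequencies have total size $O(e)$. Finally impose $D(\gamma)$ on the limit frequencies. Robustness gives the measure bound.

The pullback of $\mathcal N_\Omega$ by an affine map equals its own jet. So the part of the $n$th field beyond its jet is $(1-\operatorname{jet})\Gamma_n^*R$, which converges on $\|z\|<1/2$. The jet converges to $\mathcal N_{\Omega^*}$. ∎

## 4. Proof of Theorem A

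In (9), substitute
$$w_v=-v^2\varepsilon(\sqrt{\zeta_v}+\varepsilon I_v)e^{i\theta_v}\quad(v\in S),\qquad w_k=\varepsilon^2z_k\quad(k\notin S), \tag{12}$$
and divide the field by $\varepsilon^2$. We obtain $\mathcal N_\Omega+R$, with $\|R\|_1=O(\varepsilon)$ and
$$\Omega_k=\varepsilon^{-2}k^2+\tfrac14\mathbf 1_{k\in S}\,\mathfrak p(k)\zeta_k+\sum_{h\in S}c_hh^4\zeta_h. \tag{13}$$
The last sum cancels in admissible divisors. If $\ell\ne0$, (10) applies because $\mathfrak p(v)\ne0$. If $\ell=0$, the divisor is $\varepsilon^{-2}(k^2-h^2)$ with $k\ne h$. Hence $\Omega$ is robust, uniformly in $\varepsilon$.

Apply Proposition 3 with $\gamma\to0$ so slowly that its error $e'=C(\gamma)\varepsilon$ is $o(\gamma)$. For a set of $\zeta$ of measure tending to $1$, this gives an analytic invariant torus $W(\theta)$ of (5). Let $\omega$ be its frequency in the unscaled time $\tau$.

To return to the time $t$, put $\bar\mu=\mathbb E\mu(W)$. Since $\mu(W)$ is gauge invariant, only admissible divisors occur in the equation
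$$\omega\cdot\partial_\theta\beta=\mu(W)-\bar\mu,\qquad \mathbb E\beta=0. \tag{14}$$
Its right side is $O(\varepsilon^2e')$, so $\beta=O(e'/\gamma)=o(1)$ on a fixed strip. The diffeomorphism
$$H(\theta)=\theta+\omega\beta(\theta)/\bar\mu \tag{15}$$
conjugates $d\theta/dt=\omega/\mu$ to the linear flow with frequency $\nu=\omega/\bar\mu$. Let $U$ be the function $u$ corresponding to $W\circ H^{-1}$. The stated expansions follow from (12), (13) and the expansion of $\mu$.

The expansion of $\nu$ holds in Lipschitz norm. If $M$ is invertible, each set $\{\nu\cdot\ell=0\}$ is therefore null, and we remove an open set of measure $o(1)$ containing them all. Let $\mathcal C_\varepsilon$ be the support of Lebesgue measure restricted to the remaining compact set.

For stability, use the angle $\vartheta=H(\theta)$. Linearize the $t$-flow and parametrize the reference orbit by $\tau$. The resulting equations are
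$$\delta I_\tau=0,\qquad (\delta z_k)_\tau=i\varepsilon^2\Omega_k^*\delta z_k,\qquad \delta\vartheta_\tau=C_1(\theta)\delta z,$$
with $C_1$ analytic and gauge covariant. Thus $\|\delta z\|$ is constant. By $D(\gamma)$, $\delta\vartheta$ is linear in $\tau$ up to a bounded term. Since $\tau=t/\bar\mu+O(1)$, (8) gives the stability assertion. ∎

## 5. Preparing to open a mode

From now on $a_5\ne0$. Fix a small $\varepsilon_0>0$ depending only on $f,s,\sigma$. Constants in $\lesssim$ depend only on $f,s,\sigma$, and not on $\varepsilon_0$. Constants in $O(\cdot)$ may depend on the current family of tori and on a chosen parameter point, but not on the high indices $j,k$.

A *family* consists of a finite set $S$, a compact set $\Pi\subset\mathbb R^S$ of positive measure, and charts $\Gamma$ and frequencies $\Omega$ that are Lipschitz in $\xi\in\Pi$. In both function spaces, $\Gamma$ maps a fixed complex neighbourhood of $\mathbb T^S\times\{0\}$ biholomorphically onto an open subset of the odd functions with $\|w\|<\varepsilon_0$. We require:

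**(G1)** $\Gamma^*X=\mathcal N_\Omega+Q$, where $Q$ is bounded in $|\cdot|_L$ and $\operatorname{jet}Q=0$. Also $\sup_k|\Omega_k-k^2|_L<\infty$, and $D(\gamma)$ holds for some $\gamma>0$.

**(G2)** At real $\theta$ and $z=0$, consider the restriction of $d\Gamma$ to the variables $(z_k)$ and the $(z_k)$-component of $d\Gamma^{-1}$. They differ from the natural inclusion and projection by less than $\varepsilon_0$ in $H^s$ operator norm.

Write $w_0=\Gamma(\cdot,0)$, and let $P_0,p_0$ be the same torus in the earlier variables.

**Lemma 4.** Put $r=-i\mathbb E\kappa(P_0)$ and $\hat\Omega_k=\Omega_k-r$. Then, for some $K$,
$$|\hat\Omega_k-k^2|_L\le K/k\qquad(k\notin S). \tag{16}$$
For $k\notin S$ there is a solution $\Phi_k=a_k(\theta)e_k+\Phi_k^\perp$ of
$$(\omega\cdot\partial_\theta+i\Omega_k-dX(w_0))\Phi_k=0. \tag{17}$$
For large $k$ and real $\theta$ we have $|a_k-1|\le2\varepsilon_0$. The coefficients of $\Phi_k^\perp$ at index $h$, and all their $\theta$-derivatives, are $O(k^{-1}(1+|h-k|)^{-n})$ for every $n$.

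*Proof.* Let $C(\theta)=\partial_zQ^\theta(\theta,0)$. By $D(\gamma)$, the solution of $(\omega\cdot\partial_\theta+i\Omega_k)b_k=Ce_k$ is $O(k^{s-2})$. Set $\Phi_k=d\Gamma(\theta,0)(b_k,e_k)$. This solves (17) and is $O(k^s)$ in $H^s$, in Lipschitz norm on a complex strip. Condition (G2) gives the bound on $a_k$.

The operator $-i\partial_y^2$ has complexified eigenvalues $\pm ih^2$. Apart from the eigenvalue of $e_k$, their distance from $ik^2$ is at least $k(1+|h-k|)/2$. So (17) gives $\Phi_k^\perp=O(k^{s-1})$ in the same norm, on a smaller strip.

Take the $e_k$-component of (17), divide by $a_k$, and average. The term $\omega\cdot\partial_\theta\log a_k$ has zero average. Using (6), we get (16). In particular $r$ is real.

For localization, let $G$ be $N$ or $\Psi^{-1}-\mathrm{id}$. Translating $w_0$ by $x_0$ multiplies the exponential-basis entry $dG(w_0)_{hh'}$ by $e^{i(h-h')x_0}$. Analytic continuation to $|\operatorname{Im}x_0|<\sigma$ gives
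$$|dG(w_0)_{hh'}|\lesssim\varepsilon_0e^{-\sigma|h-h'|/2}. \tag{18}$$
The same argument applies to $d\rho(P_0)$. The coefficients of $\Phi_k$ are initially $O((1+|h-k|)^s)$. By (18), each use of (17) on a slightly smaller strip gains a factor $k^{-1}(1+|h-k|)^{-1}$ off $e_k$. Iteration proves the last assertion. ∎

Call a family *good* if also:

**(G3)** $\hat\Omega_v(\xi)=\xi_v$ for $v\in S$.

**(G4)** For every $k\notin S$ and $\ell\in\mathbb Z^S$, we have $\xi\cdot\ell+\hat\Omega_k(\xi)\ne0$ almost everywhere.

The tori of Section 4 form a good family for small $\varepsilon$. Indeed, use $\varepsilon^2z_k$ as normal variables. The differential of the inverse of (12) is $O(\varepsilon^{-2})$, and the KAM map is $\mathrm{id}+o(1)$. This gives (G2). By (13),
$$\hat\Omega_k=k^2+\tfrac14\varepsilon^2\mathbf 1_{k\in S}\,\mathfrak p(k)\zeta_k+o(\varepsilon^2)$$
in Lipschitz norm, uniformly in $k$. So $\xi=\hat\Omega|_S$ is a bi-Lipschitz parameter. In this parameter each $\hat\Omega_k$, $k\notin S$, is positive and has Lipschitz constant $o(1)$. This gives (G4).

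### Divisors involving a high mode

Choose an infinite set $\mathcal J$ of primes $j\equiv3\pmod4$ with the following property. For each pair of integers $n\ge1$, $m\ne0$, the number $nj^2+m$ is a square for only finitely many $j\in\mathcal J$. A diagonal selection gives such a set, because each of these Pell equations has $O(\log X)$ solutions with $j\le X$. For $j\in\mathcal J$, the equation $2j^2=k^2+h^2$ in positive integers forces $k=h=j$.

For a good family, let $\Pi_j\subset\Pi$ be the compact set where $\Omega$ satisfies $D(j^{-8})$ for the tangential set $S^+=S\cup\{j\}$.

**Lemma 5.** Almost every $\xi\in\Pi$ belongs to $\Pi_j$ for all large $j\in\mathcal J$. For large $j$, the frequencies $\Omega(\xi)$ are robust for $S^+$ on $\Pi_j\times[1,2]$.

*Proof.* The admissible divisors are
$$\Delta=\xi\cdot\ell+n\hat\Omega_j+\hat\Omega\cdot l,\qquad |n|\le|\ell|_1+2.$$
Put $L=16K+1$. If $|\ell|>L$ and $j$ is large, (16) gives $\operatorname{Lip}(\Delta-\xi\cdot\ell)\le|\ell|/4$. Only $[l]=O(j^2|\ell|)$ matters. By (10), these divisors exclude measure $O(j^{-8}j^6)$, which is summable in $j$. Borel–Cantelli disposes of them.

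We claim that, for almost every $\xi$, the divisors with $|\ell|\le L$ are bounded away from zero for large $j\in\mathcal J$. Otherwise take a sequence with $j\to\infty$, $\Delta\to0$ and $(\ell,n)$ fixed. Condition $D(\gamma)$ for $S$ implies $n\ne0$.

Pass to a subsequence along which the signs in $l$ are fixed and each of its indices is fixed or tends to infinity. At least one index tends to infinity. The sum of $nj^2$ and the signed squares of the unbounded indices is a bounded integer. We may assume it equals a constant $m$. There are two cases.

- If no index is fixed, then $\xi\cdot\ell+m=0$. For almost every $\xi$ this forces $\ell=0$ and $m=0$. Admissibility then gives $j^2=k^2$ or $2j^2=k^2+h^2$, with $k,h\ne j$. This is impossible.
- If one index $k$ is fixed, then $nj^2\pm h^2=m$. The choice of $\mathcal J$ gives $m=0$. Hence $\xi\cdot\ell\pm\hat\Omega_k=0$, which (G4) excludes.

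The claim implies $D(j^{-8})$ for these divisors, since only $[l]=O(j^2)$ matters.

For robustness, use (10) in $\xi$ when $|\ell|>L$. For $|\ell|\le L$, the bound $|\Delta|\ge c(j)[l]$ on $\Pi_j$ survives small perturbations. ∎

### The approximate torus

For $\xi\in\Pi_j$ and a constant vector $I_*\in\mathbb R^S$, substitute
$$I=\delta\tilde I+\delta^2I_*,\qquad z_j=\delta(1+\tilde I_j/2)e^{i\varphi},\qquad z_k=\delta\tilde z_k\quad(k\notin S^+). \tag{19}$$
The field becomes $\mathcal N_\Omega+O(\delta)$ for the tangential set $S^+$, holomorphically in $\delta$. For $n=1,\dots,4$, solve (11) for the current coefficient of $\delta^n$, and apply the time-one map of $\delta^nG$. We obtain
$$\mathcal N_{\Omega^\delta}+\delta Q^\delta+O_j(\delta^5),\qquad \operatorname{jet}Q^\delta=0,\qquad \Omega^\delta=\Omega+\delta^2T+O_j(\delta^4). \tag{20}$$
Here $T$ is bounded in $|\cdot|_L$, and $O_j$ allows dependence on $j$. Odd powers are absent from $\Omega^\delta$ because the construction is invariant under
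$$(\delta,\varphi,\tilde I,\tilde z_k)\mapsto(-\delta,\varphi+\pi,-\tilde I,-\tilde z_k).$$
The estimate for (11), used twice in $H^s$, also gives
$$\sup_k|T_k|=O\big(j^C(1+|I_*|)\big). \tag{21}$$

Let $w^\delta,P^\delta,p^\delta$ be the images of the new zero section. Define $T_\infty$ by
$$\mathbb E\kappa(P^\delta)=i(r+\delta^2T_\infty)+O_j(\delta^3).$$
Put $\psi_k=d\Psi^0(p_0)^{-1}\Phi_k$ and $\partial^\delta=\omega^\delta\cdot\partial_\theta+\Omega_j^\delta\partial_\varphi$. By (20),
$$\partial^\delta p^\delta=X^0(p^\delta)+O_j(\delta^4),\qquad p^\delta=\sum\delta^np_n,\qquad p_1=e^{i\varphi}\psi_j+\text{c.c.} \tag{22}$$
For $k\notin S^+$, apply the construction of Lemma 4 to the vector $\delta^{-1}e_k$ in (20), order by order in $\delta$. This gives
$$(\partial^\delta+i\Omega_k^\delta-dX^0(p^\delta))(\psi_k+\delta\psi'+\delta^2\psi'')=O_{j,k}(\delta^3). \tag{23}$$
By the symmetry above, $p_2$ has only even harmonics in $\varphi$, and $\psi'$ only odd ones.

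## 6. The twist of a high mode

**Proposition 6.** Fix $\xi_*$ that belongs to $\Pi_j$ for all large $j\in\mathcal J$. For large $j\in\mathcal J$ one can choose $I_*$ so that, at $\xi_*$,
$$T_S:=T|_S=O(1),\qquad |T_j+\tfrac14a_5j^2|+|T_\infty|\lesssim\varepsilon_0j^2,\qquad |T_k|\lesssim\varepsilon_0k^2\quad(k\ge1.4j).$$

### Waves

Let $Y(\theta,x)$ be the diffeomorphism associated with $p_0$. Derivatives of $X^0$ and $\Psi^0$ are taken at $p_0$. A *wave* of frequency $n$ is a function $e^{inY}g(\theta,x)$, possibly multiplied by a power of $e^{i\varphi}$.

A sum of boundedly many waves is $O(\beta)$ if its amplitudes $g$ are $O(\beta)$ in every $C^r$. It has *size* $\beta$ if, in addition, their sup norms are $\lesssim\beta$ for large $j$. In particular, an $O(\beta/j)$ sum has size $\varepsilon_0\beta$.

Integration by parts shows that $\partial^{-1}$ maps an $O(\beta)$ wave to an $O(\beta/(1+|n|))$ wave of the same frequency. It also shows that the mean of a wave decays faster than any power of $|n|$.

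An error is *negligible* if it can be made smaller than any prescribed power of $1/j$ in any prescribed $C^r$. Below, all frequencies are bounded by a fixed power of $j$, and only finitely many derivatives and powers of $j$ are lost. We therefore omit negligible errors.

Put $\mathcal L=\omega\cdot\partial_\theta-dX^0$. For odd $g$, let $\pi_kg$ be the angular average of the $z_k$-component of $d\Gamma^{-1}d\Psi^0g$. We need four facts, for $k\ge j$.

**(a) Floquet modes.** By Lemma 4, (18) and (8), $\psi_k=\psi_k^++\psi_k^-$ is a sum of two waves of frequencies $\pm k$, and $\psi_k-e_k\circ Y$ has size $\varepsilon_0$. The two frequencies are separated, so each $(\mathcal L+i\Omega_k)\psi_k^\pm$ is negligible.

**(b) Solvability.** By (G1), $\pi_k\psi_k=1$ and $\pi_k(\mathcal L+i\Omega_k)=0$. Suppose $g$ has size $\beta$ and frequencies of modulus at most $3k$. Then $\|g\|_{H^s}\lesssim k^s\beta$, so (G2) and (8) give
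$$|\pi_kg-\mathbb E(g\circ\chi)_k|\lesssim\varepsilon_0\beta.$$
In particular $|\pi_kg|\lesssim\beta$.

**(c) Smooth corrections.** If $q(\theta,x)$ is odd and $O(1)$ in sufficiently many derivatives, then
$$\pi_k\,d^2X^0[\psi_k,q]=O(k).$$
Indeed, differentiating $d\Psi^0X^0=X\circ\Psi^0$ twice gives
$$d\Psi^0\,d^2X^0[\psi_k,q]=d^2N[\Phi_k,d\Psi^0q]+d^2\Psi^0[\psi_k,\mathcal Lq]-(\omega\cdot\partial_\theta+i\Omega_k-dX)\,d^2\Psi^0[\psi_k,q].$$
The last term does not contribute to $\pi_k$. The other two are $O(k^{s+1})$ in $H^s$, because the second differential of $p\mapsto p\circ\chi$ loses at most one derivative in each argument. Taking the $z_k$-component gains $k^{-s}$.

**(d) Inversion on waves.** Let $g$ be an $O(\beta)$ wave of frequency $n$. Suppose $m\in\mathbb R$ and $\min_\pm|m\pm n^2|\gtrsim j(1+|n|)$. Then $(\mathcal L+im)h=g$ has, up to a negligible error, a wave solution
$$h=(im+n^2J)^{-1}\big(g+O(\beta/j)\big). \tag{24}$$
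Indeed, $\mu AY_x^2=J$, so $\mathcal L$ acts on amplitudes as $n^2J+O(1+|n|)$. Each term of a finite Neumann series gains a factor $1/j$.

This construction respects the gauge symmetry and the reflection in $x$. For $m=\pm2\Omega_j$ or $m=\Omega_k\pm\Omega_j$, it gives the true odd gauge-covariant solution, up to a negligible error. To see this, write the equation for the difference in the chart. It is triangular, and its divisors are admissible for $S^+$. So $D(j^{-8})$ bounds its inverse polynomially in $j$, with a fixed loss of $\theta$-derivatives. Ellipticity of $\mathcal L$ in $x$ supplies the higher $x$-derivatives. The same argument shows that the unforced nonzero harmonics of $p_2$ and $\psi'$ vanish.

### Proof of Proposition 6

**Step 1: the second-order term.** At order $\delta^2$, (22) reads
$$(\mathcal L+\Omega_j\partial_\varphi)p_2+T_S\cdot\partial_\theta p_0=\tfrac12d^2X^0[p_1,p_1].$$
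The right side has $\varphi$-harmonics $0,\pm2$. Its waves of frequency $\pm2j$ have size $\varepsilon_0j^2$, since $|d^2F|\lesssim\varepsilon_0$ on the torus. Its waves of frequency zero are $O(1)$, because $\partial_x^2$ stands outside $F$ in (2).

Fact (d) applies to every term except the one with frequency and harmonic both zero. Thus $p_2=p_{\rm osc}+q(\theta,x)$, where $p_{\rm osc}$ is real, has size $\varepsilon_0$, and
$$\mathcal Lq+T_S\cdot\partial_\theta p_0=O(1).$$
The mean $I$-component of $d\Gamma^{-1}d\Psi^0q$ is $I_*$ plus a constant. This constant is polynomially bounded in $j$, by the estimate for (11). Choose $I_*$ to make the mean zero. A translation $\theta\mapsto\theta+\delta^2c$, which changes neither $T$ nor $T_\infty$, also makes the mean $\theta$-component zero.

The triangular system in the chart, $D(\gamma)$ for $S$, and ellipticity now give $q=O(1)$ and $T_S=O(1)$.

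By (21), $\sup_k|T_k|$ is polynomially bounded in $j$. So the required estimate for $T_k$ is automatic beyond a fixed power of $j$. We consider only the remaining $k$.

**Step 2: the coefficient $T_j$.** Apply $\pi_j(e^{-i\varphi}\,\cdot)$ to the order $\delta^3$ of (22):
$$iT_j=\pi_j\Big(e^{-i\varphi}\big(d^2X^0[p_1,p_2]+\tfrac16d^3X^0[p_1,p_1,p_1]\big)-T_S\cdot\partial_\theta\psi_j\Big).$$
The terms with $q$ and $T_S$ contribute $O(j)$. The term with $p_{\rm osc}$ has size $\varepsilon_0j^2$.

In the cubic term, replace the coefficients by their values at zero background, and replace $\psi_j$ by $e_j\circ Y$. Also drop the terms containing $\partial^{-1}p_1$ or $\partial^{-2}p_1$. The error has size $\varepsilon_0j^2$. What remains comes from $a_5|p|^2p$ in $F$ and from $-2a_5\langle|p|^2\rangle$ in $\mu$. Its $e^{i\varphi}$-harmonic is
$$-ia_5\,\partial_y^2(\sin^3jy-\sin jy)\big|_{y=Y}.$$
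The coefficient of $\sin jy$ is $-ia_5j^2/4$. Fact (b) gives the estimate for $T_j$.

**Step 3: the coefficient $T_\infty$.** Write $P_n,\chi_n$ for the Taylor coefficients in $\delta$. From $Y_x=(\mu\lambda)^{-1/2}$, we see that $\chi_1$ is a sum of $O(1/j)$ waves in $y$ and that $\chi_2=O(1)$ in $C^1$. Expanding $P=p\circ\chi$ then gives $\|P_1\|_{C^1}\lesssim j$ and $\|P_2\|_{C^1}=O(j)$. Now
$$iT_\infty=\mathbb E\big(d\kappa(P_0)P_2+\tfrac12d^2\kappa(P_0)[P_1,P_1]\big).$$
The first term is $O(j)$. Lemma 2 gives $d^2\kappa(0)[P_1,P_1]=O(1)$. Holomorphy on $C^1$ gives $\|d^2\kappa(P_0)-d^2\kappa(0)\|\lesssim\varepsilon_0$. Hence $|T_\infty|\lesssim\varepsilon_0j^2$.

**Step 4: the coefficients $T_k$ for $k\ge1.4j$.** Put $\mathcal T=\mathcal L+\Omega_j\partial_\varphi+i\Omega_k$ and $\mathcal B=d^2X^0[p_1,\cdot]$. Equation (23) gives $\mathcal T\psi'=\mathcal B\psi_k$ and
$$iT_k=\pi_k\Big(\mathcal B\psi'+d^2X^0[p_2,\psi_k]+\tfrac12d^3X^0[p_1,p_1,\psi_k]-T_S\cdot\partial_\theta\psi_k\Big).$$
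Treat the last three terms as in Step 2. The principal part of the $\varphi$-average of the cubic term is
$$-ia_5\,\partial_y^2\big((2\sin^2jy-1)\sin ky\big).$$
Its $\sin ky$ coefficient vanishes because $k\ne j$. These three terms therefore contribute $\lesssim\varepsilon_0k^2$.

The term $\mathcal B\psi'$ requires a cancellation. The source $\mathcal B\psi_k^+$ has size $\varepsilon_0k^2$ and frequencies $n=k\pm j$. For $m=\Omega_k\pm\Omega_j$, with independent signs,
$$|m-n^2|\gtrsim jk,\qquad |m+n^2|\gtrsim k^2.$$
By (a), the amplitude of $\psi_k^+$ is bounded away from zero and lies within $O(1/k)$ of the $(-i)$-eigenspace of $J$. So (24) shows that the corresponding part of $\psi'$ is
$$\Theta\psi_k^++h.$$
Here $\Theta$ is a *scalar* sum of waves of frequencies $\pm j$ and size $\varepsilon_0k/j$. The sum $h$ has frequencies $k\pm j$ and size $\varepsilon_0$.

Write $\simeq$ for equality up to waves of size $\varepsilon_0k^2$ and frequency at most $3k$ in modulus. The principal part of $\mathcal B$ is $\partial_x^2(A_1\,\cdot)$, where $A_1$ has frequencies $\pm j$ and size $\varepsilon_0$. Since $\Theta_x$ has size $\varepsilon_0k$, Leibniz' rule gives
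$$\mathcal B(\Theta\psi_k^++h)\simeq\Theta\mathcal B\psi_k^+=\Theta\mathcal T(\Theta\psi_k^+)+\Theta\mathcal Th.$$
The lower-order terms of $\mathcal B$, including those that differentiate $\mu$, contribute only $O(k^2/j)$ here.

The commutator $[\mathcal T,\Theta]h$ has size $(j^2+jk)(\varepsilon_0k/j)\varepsilon_0$. Hence $\Theta\mathcal Th\simeq\mathcal T(\Theta h)$. Since $\mathcal T\psi_k^+$ is negligible, we also have
$$\mathcal T(\Theta^2\psi_k^+)-2\Theta\mathcal T(\Theta\psi_k^+)=-2\mu A\,\Theta_x^2\,\psi_k^++O(k^2/j^2)\simeq0.$$
Combining these relations,
$$\mathcal B(\Theta\psi_k^++h)\simeq\mathcal T\big(\tfrac12\Theta^2\psi_k^++\Theta h\big).$$
Add the reflected identity for $\psi_k^-$. Since $\pi_k\mathcal T=0$ on odd functions, (b) gives $|\pi_k\mathcal B\psi'|\lesssim\varepsilon_0k^2$. ∎

## 7. Proof of Theorem B

**Proposition 7.** Every good family $(S,\Pi)$ has a good successor $(S\cup\{j\},\Pi^+)$, together with a continuous map $\Pi^+\to\Pi$. At corresponding parameters, the changes in the torus, in $\Omega|_S$, and in the solution $\beta$ of (14) can be made uniformly as small as desired.

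*Proof.* Almost every $\xi_*\in\Pi$ satisfies Lemma 5 and the inequalities (G4). Almost every $\xi_*$ also lies in the support of Lebesgue measure on each $\Pi_j$ containing it. Fix such a point. Take $j\in\mathcal J$ large, and take $I_*$ from Proposition 6. Let $\Pi'$ be the intersection of $\Pi_j$ with a small closed ball about $\xi_*$.

*Construction.* In (20), use $(\xi,\delta/\delta_0)\in\Pi'\times[1,2]$ as parameters, and rescale the non-angular variables by $\delta_0^2$. The perturbation becomes $O_j(\delta_0^3)$. By Lemma 5, the frequencies are robust uniformly in small $\delta_0$.

Choose $\gamma$ so that the loss in Proposition 3 is less than $\operatorname{meas}\Pi'$, and then take $\delta_0$ small. We obtain invariant tori on a compact parameter set of positive measure. They and their frequencies differ from $w^\delta$ and $\Omega^\delta$ by $O_j(\delta_0^3)$ in Lipschitz norm. Condition (G1) holds.

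In the variables (19), the total affine transformation is $\mathrm{id}+O_j(\delta_0)$. The inverse of (19) has differential $O_j(\delta_0^{-1})$. If we use $\delta\tilde z_k$ as the new normal variables, the operators in (G2) therefore change by $O_j(\delta_0)$. So (G2) persists.

The strip of analyticity and $\gamma$ are independent of $\delta_0$. Subtracting the two equations (14) shows that $\beta$ also changes by $O_j(\delta_0)$.

*Verification of (G3).* Put $\mathsf t=\delta^2$ and $\hat T_k=T_k(\xi_*)-T_\infty(\xi_*)$. By the definition of $r$ in Lemma 4, the new reduced frequencies are
$$\hat\Omega_k^+(\xi,\mathsf t)=\hat\Omega_k(\xi)+\mathsf t\hat T_k+E_k(\xi,\mathsf t). \tag{25}$$
The norms $|E_k|_L$, taken in $(\xi,\mathsf t)$, are $O_j(\operatorname{diam}\Pi')+o(1)$ as $\delta_0\to0$, uniformly in $k$. We may thus assume that $\operatorname{diam}\Pi'$, $|\mathsf t\hat T_k|$ and $|E_k|_L$ are at most $1/j$.

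Since $\varepsilon_0$ is small, Proposition 6 gives $|\hat T_j|\ge|a_5|j^2/8$ and $\hat T_S=O(j^2)$. Set $\xi^+=\hat\Omega^+|_{S^+}$. For differences between two parameter points, (16) and (25) give
$$|\Delta\xi|\le2|\Delta\xi_S^+|+O(j^2)|\Delta\mathsf t|,\qquad \tfrac18|a_5|j^2|\Delta\mathsf t|\le|\Delta\xi_j^+|+O(1/j)(|\Delta\xi|+|\Delta\mathsf t|).$$
For large $j$, the map $(\xi,\mathsf t)\mapsto\xi^+$ is therefore bi-Lipschitz. Its image $\Pi^+$ has positive measure, and (G3) holds in this parameter.

*Verification of (G4).* Suppose that, for some $k\notin S^+$,
$$\ell\cdot\hat\Omega_S^++n\hat\Omega_j^++\hat\Omega_k^+=0 \tag{26}$$
on a set of positive measure. If $\ell\ne0$, Fubini's theorem gives two points of this set with the same $\mathsf t$ and with $\Delta\xi$ parallel to $\ell$. Comparing them gives
$$|\ell|=O\big((1+|n|)/j+1/k\big). \tag{27}$$
This is trivially true also for $\ell=0$.

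If $n=0$, then $\ell$ and $k$ are bounded independently of $j$. The left side of (26) is $\xi_*\cdot\ell+\hat\Omega_k(\xi_*)+O(1/j)$. It is nonzero for large $j$, by the choice of $\xi_*$.

If $n\ne0$, then (26) and (27) give
$$k^2+nj^2=O(1+|n|/j).$$
As $k\ne j$, for large $j$ this forces $n\le-2$, $k\ge1.4j$ and $k^2\le2|n|j^2$. So (27) gives $|\ell|=O(|n|/j)$. Now compare two points of the set with the same $\xi$. By Proposition 6,
$$\tfrac18|a_5||n|j^2\le|n\hat T_j|\le|\hat T_k|+O(j|n|)\lesssim\varepsilon_0|n|j^2.$$
This is impossible for small $\varepsilon_0$. ∎

The smallness required of $\varepsilon_0$ does not depend on the family. We can therefore iterate Proposition 7 indefinitely.

Start with the family of Section 4, restricted to a small neighbourhood of $\zeta$. It has positive measure, by the definition of $\mathcal C_\varepsilon$. We obtain good families $(S_n,\Pi_n)$, with tori $W_n$, tangential frequencies $\omega_n$ and functions $\beta_n$.

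By compactness, there is a common lower bound $c_n>0$ on $\Pi_n$ for
$$|\omega_n\cdot\ell|\quad\Big(0<|\ell|\le n,\ \sum\ell_v=0\Big)\qquad\text{and}\qquad \|W_n(\theta)-W_n(\theta')\|\quad\big(\operatorname{dist}(\theta,\theta')\ge1/n\big).$$
Choose the changes so that their sum is arbitrarily small, and so that their sum after stage $n$ is less than $c_n/(3n)$.

The inverse limit of the nonempty compact sets $\Pi_n$ is nonempty. Fix a point in it, and put $S_\infty=\bigcup S_n$. Then $W_n$ and $\beta_n$ converge uniformly on $\mathbb T^{S_\infty}$ to continuous maps $W$ and $\beta$. Each coordinate of $\omega_n$ converges, giving a vector $\omega$.

By the choice of $c_n$, the map $W$ is injective, and $\omega\cdot\ell\ne0$ for all nonzero finitely supported $\ell$ of zero sum. Passing to the limit in Duhamel's formula shows that $W(\theta+\omega\tau)$ solves (5) in $H^{s,\sigma}$.

It remains to restore the time $t$. The integrated form of (14) passes to the limit:
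$$\int_0^\tau\mu(W(\theta+\omega\tau'))\,d\tau'=\bar\mu\tau+\beta(\theta+\omega\tau)-\beta(\theta). \tag{28}$$
Define $H$ by (15). It is continuous and maps each orbit into itself. The left side of (28) is an increasing bijection of $\mathbb R$, so $H$ is onto.

If $H(\theta')=H(\theta)$, then $\theta'=\theta+\omega\tau$ with $\bar\mu\tau=\beta(\theta)-\beta(\theta')$. Equation (28) forces $\tau=0$. Hence $H$ is a homeomorphism. By (28), it conjugates the $t$-flow to the linear flow with frequency $\nu^\infty=\omega/\bar\mu$.

Let $U_\infty$ be the function $u$ corresponding to $W\circ H^{-1}$. It has properties 1 and 3. Property 2 follows by taking the initial neighbourhood and all later changes small enough.

The solutions are almost periodic because $U_\infty$ is continuous on a compact group. If one were quasi-periodic, composition with $U_\infty^{-1}$ would place all $\nu^\infty_v$ in a finitely generated group. Property 3 rules this out. ∎

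## References

[BBM] P. Baldi, M. Berti, R. Montalto, *KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation*, Math. Ann. 359 (2014); *KAM for autonomous quasi-linear perturbations of KdV*, arXiv:1404.3125.

[BGR] J. Bernier, B. Grébert, T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.

[BP] J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.

[CMP] L. Corsi, R. Montalto, M. Procesi, *Almost-periodic response solutions for a forced quasi-linear Airy equation*, arXiv:2006.00313.

[FP] R. Feola, M. Procesi, *KAM for quasi-linear autonomous NLS*, arXiv:1705.07287.

[H] G. Huang, *Infinite-dimensional invariant tori for generalized Benjamin–Ono equations on the circle*, arXiv:2612.03140.

[HO] N. Hayashi, T. Ozawa, *Remarks on nonlinear Schrödinger equations in one space dimension*, Differential Integral Equations 7 (1994).

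[KP] S. Kuksin, J. Pöschel, *Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schrödinger equation*, Ann. of Math. 143 (1996).

[P1] J. Pöschel, *A KAM-theorem for some nonlinear partial differential equations*, Ann. Scuola Norm. Sup. Pisa 23 (1996).

[P2] J. Pöschel, *On the construction of almost periodic solutions for a nonlinear Schrödinger equation*, Ergodic Theory Dynam. Systems 22 (2002).

[WY] Y. Wu, X. Yuan, *Infinite-dimensional invariant tori for the perturbed modified KdV equation*, arXiv:2611.24652.

[YY] Z. You, X. Yuan, *Quasi-periodic dynamics for multi-dimensional quasi-linear Schrödinger equations via resonant mode control*, arXiv:2601.13611.
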